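\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\def\M{\mathcal{M}}
\def\hM{\widehat{\mathcal{M}}}
\def\V{\mathcal{V}}
\def\cP{\mathcal{P}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\UU{\mathbb{U}}
\def\eps{\varepsilon}
\def\oH{\overline{H}}
\def\Vol{{\rm Vol}}
\def\Aut{{\rm Aut}}
\def\sys{{\rm sys}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{Volumes of moduli spaces of flat surfaces via angle structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sauvaget proved that the Veech volume of the moduli space of flat surfaces with given cone angles is a piecewise polynomial divided by a product of sines, provided that the angles are rational and non-integral multiples of $2\pi$. We give a direct proof, which uses neither $k$-differentials nor intersection theory and does not need the angles to be rational. On a Delaunay cell, Veech's form has constant coefficients in the angles of the triangles and the areas of the kites around the edges. Stokes' formula then allows us to replace each cell by a finite union of rational polytopes.
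\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

A {\em flat surface} is a closed, connected, oriented surface glued from finitely many Euclidean triangles, with vertices numbered $x_1,\ldots,x_n$. Its {\em type} is the vector $a\in\RR_{>0}^n$ for which the total angle at $x_i$ is $2\pi a_i$. In genus $g$, the types form the open simplex
$$
\Delta_{g,n}^+=\{a\in\RR_{>0}^n : a_1+\cdots+a_n=r\},\qquad\text{where } r\coloneqq 2g-2+n>0 .
$$
We write $\M(a)$ for the moduli space of flat surfaces of type $a$, up to orientation-preserving similarities that respect the numbered points.

\subsection{Veech volumes}

Veech~\cite{Vee} constructed a measure $\nu_a$ on $\M(a)$, which we recall in Section~\ref{ssec:veech}. Let $\Vol(a)$ be its total mass. For convex spheres this is Thurston's complex hyperbolic volume~\cite{Thu}, computed by McMullen~\cite{McM} and again by Koziarz--Nguyen~\cite{KN}. Ghazouani--Pirio~\cite{GP} studied tori with two cone points. Sauvaget~\cite{Sau} computed $\Vol(a)$ in every genus when $a$ is rational and has no integral coordinate. We give a new proof of his theorem.

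A function on $\Delta_{g,n}^+$ is called a {\em rational piecewise polynomial} if, for some finite arrangement of rational affine hyperplanes, it agrees on the closure of each chamber with a polynomial with rational coefficients. Such a function is continuous.

\begin{theorem}\label{th:main}
Let $n\geq 2$. There is a rational piecewise polynomial $\V\colon\Delta_{g,n}^+\to\RR$, of degree at most $4g-3+n$, such that
$$
\Vol(a)=q(a)^{-1}\,\V(a),\qquad q(a)=\frac{(-1)^{g-1+n}\,r!}{4\,(2\pi)^{r}}\prod_{i=1}^n 2\sin(\pi a_i),
$$
for every real vector $a\in\Delta_{g,n}^+$ with no integral coordinate. The function $\V$ is given by the finite formula~\eqref{for:V}.
\end{theorem}

For rational $a$ this is~\cite[Theorem~0.2]{Sau}, where the degree is also established as an upper bound. For irrational $a$ the equality is conjectured there, and it is obtained for almost every $a$ in~\cite[Corollary~0.4]{Sau}. In genus $0$, Nguyen~\cite{Ngu2} proved it for all real non-integral angles by intersection theory. The other results of~\cite{Sau}, namely the flat recursion, the Masur--Veech volumes at fixed $k$, and the statements about integral angles, are neither used nor reproved here.

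\subsection{Angle structures versus pluri-canonical divisors}

The proof in~\cite{Sau} approximates $\M(a)$ by strata of $k$-differentials with $k\to\infty$. It needs two compactifications of these strata~\cite{BCGGM1,BCGGM2}, the finiteness of their volumes~\cite{Ngu1}, and the behavior of the area metric at their boundary~\cite{CMZ}. It also needs Pixton's formula for double ramification cycles, its polynomiality, and the integrals of $\psi$-classes on these cycles~\cite{BHPSS,Spe,CSS}.

Our proof has three external inputs: Veech's construction of $\nu_a$ with his determinant formula, Delaunay triangulations, and the basic integration theory of subanalytic sets. It goes as follows.
\begin{enumerate}[leftmargin=20pt]
\item Angles and kite areas map each Delaunay cell to a polytope. The form $q(a)\nu_a$ is the pull-back of a form with constant coefficients (Proposition~\ref{pr:kite}).
\item Replacing the law of sines by a piecewise linear rule gives a second map from the cell to the same polytope. By Stokes' formula, the two maps give the same integral after summing over the cells (Theorem~\ref{th:comparison}).
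\item For the second map, the integral is that of a polynomial form over rational polytopes. This gives the theorem for almost every $a$. A rank computation (Proposition~\ref{pr:nomass}) shows that no mass is lost when $a$ moves, which gives it for every $a$.
\end{enumerate}

\subsection{Earlier ideas}

Integrating constant forms over cells indexed by ribbon graphs is the method of Kontsevich~\cite{Kon}. Angle structures come from Rivin~\cite{Riv}, and Charbonnier--David--Eynard~\cite{CDE} wrote Chern forms in Delaunay angles on the sphere. Our coordinates on the cells are Penner's~\cite{Pen}; see~\cite{GLSW} for their relation to Euclidean triangulations. The comparison between Veech's measure and the curvature of the area is also the starting point of~\cite{Sau}. The two optimization problems of Section~\ref{sec:tropical} are modeled on Fujishige's optimal base~\cite{Fuj} and on Schmeidler's nucleolus with Kohlberg's criterion~\cite{Sch,Koh}. Section~\ref{sec:cylinders} adapts the observation of Masur--Smillie~\cite{MS} that long Delaunay edges cross cylinders. Finally, Tan--Wang--Zhang~\cite{TWZ} recently proved piecewise polynomiality for hyperbolic cone surfaces and studied the limit of zero area. They work on the Deligne--Mumford compactification, with a quadratic minimization on stable graphs.

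\section{From angle structures to volumes}\label{sec:vol}

We set up the two maps and deduce Theorem~\ref{th:main} from three statements about them: Proposition~\ref{pr:tropical}, Theorem~\ref{th:comparison} and Proposition~\ref{pr:nomass}. These are proved in Sections~\ref{sec:tropical}, \ref{sec:comparison} and~\ref{sec:cylinders} respectively.

\subsubsection*{Conventions}
We assume $n\geq2$ and put $da=da_1\wedge\cdots\wedge da_{n-1}$. Integrals over moduli spaces are orbifold integrals. {\em Definable} means globally subanalytic; semialgebraic maps and $\arccos$ are definable. A {\em chain} is a finite integral combination of bounded, oriented, definable submanifolds of $\RR^N$ of the same dimension. A form {\em vanishes on} a definable set if it restricts to zero on the strata of a smooth definable stratification. This does not depend on the stratification. We use the following standard facts (see~\cite{DM,Har} and~\cite[Chapter~4]{Val}).
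\begin{enumerate}[label=(D\arabic*),leftmargin=32pt]
\item A chain has finite volume. The volume is uniformly bounded in a definable family contained in a fixed ball.
\item The boundary of a chain is a chain, and Stokes' formula holds.
\item Let $Z_t$ be the slices of a chain $Z\subset(0,1)\times\RR^N$. There is a chain $Z_0$, contained in the set of limit points of $Z_t$ as $t\to0$, such that $\int_{Z_t}\xi\to\int_{Z_0}\xi$ for every continuous form $\xi$.
\end{enumerate}
Fact (D3) follows from the other two. For smooth $\xi$, apply Stokes' formula to $Z\cap\{t<\tau\}$ and let $\tau\to0$; then approximate. We apply these facts to bounded definable maps by passing to their graphs.

\subsection{Charts and Veech's measure}\label{ssec:veech}

Let $\hM$ be the moduli space of flat surfaces of all types. Cut a surface $\Sigma$ into a disk along $r+1$ edges of a geodesic triangulation, and develop the disk in $\CC$. The $j$-th cut gives two sides $z_j$ and $-\lambda_jz_j$, with $\lambda_j$ in the unit circle $\UU$, and
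$$
\Phi(z,\lambda)\coloneqq\sum_{j=0}^{r}(1-\lambda_j)z_j=0 .
$$
The $\lambda_j$ are the values of the holonomy on a basis of $H_1(\Sigma\setminus\{x_1,\ldots,x_n\},\ZZ)$. Veech's charts identify $\hM$ locally with $\{\Phi=0\}/\CC^*$. Fixing $a$ confines $\lambda$ to a torus of dimension $2g$. Let $\Theta_0$ be its Haar form of mass $1$, oriented by the intersection pairing, and let $\Theta=\Theta_0\wedge da$.

The map $\Phi$ is a submersion even when $a$ is fixed. If $\lambda\neq1$, vary $z$. If $\lambda=1$, vary $\lambda$: the derivatives are $i$ times the real combinations of the absolute periods of a translation surface, and these span $\CC$. So $\hM$ is an orbifold of dimension $3r-1$, and $a\colon\hM\to\Delta_{g,n}^+$ is a submersion. The complex structures and $\Theta$ orient each chart. On the dense set $\lambda\ne1$, this is the orientation given by $\Theta$ and the complex structure of the {\em leaves} $\{\lambda=\text{constant}\}$, so it does not depend on the chart.

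For $\lambda\neq1$, the space $V_\lambda=\{z:\Phi(z,\lambda)=0\}$ has complex dimension $r$, and the area $A$ is a Hermitian form on it. Suppose that $a$ has no integral coordinate. Veech equips $V_\lambda$ with a Lebesgue measure for which, in a basis of volume one,
\begin{equation}\label{for:det}
\det A=\pi^r q(a)/r!
\end{equation}
(\cite[Lemma~14.32]{Vee}, in the normalization of~\cite{Sau}). A subset of a leaf is given the Lebesgue measure of the part $\{A\leq1\}$ of the cone over it. The measure $\nu_a$ is the product of this leafwise measure with $\Theta_0$.

\subsection{Delaunay cells and their parameters}

A triangulation is dual to a trivalent ribbon graph $G$ of genus $g$ with $n$ numbered faces, $2r$ vertices and a set $E$ of $3r$ edges. There are finitely many such graphs. We write $e=\{h,\bar h\}$ for an edge and its two halves. A function on edges is also regarded as a function on half-edges.

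A {\em cycle} always means a simple cycle. A {\em core} is a non-empty subgraph $H$ whose vertices have valence $2$ or $3$ in $H$. Every core contains a cycle. The third half-edge at a bivalent vertex of $H$ is called {\em outer}. We put $r_H=|E(H)|-|V(H)|$. This is half the number of trivalent vertices of $H$, so $r_H<r$ unless $H=G$.

A half-edge $h$ at a vertex $v$ is a side of a triangle. Let $l_h$ be its length, $\pi\alpha_h$ the opposite angle, and $R_v$ the circumradius. The signed area between the side and the circumcenter is
\begin{equation}\label{for:K}
K_h=\tfrac14\,l_h^2\cot\pi\alpha_h=\tfrac12\,l_hR_v\cos\pi\alpha_h=\tfrac12R_v^2\sin2\pi\alpha_h .
\end{equation}
The three numbers $K_h$ at $v$ add up to the area of the triangle. To an edge we attach
$$
\theta_e=1-\alpha_h-\alpha_{\bar h},\qquad K_e=K_h+K_{\bar h},\qquad y_e=\frac{\cos\pi\alpha_h+\cos\pi\alpha_{\bar h}}{l_e}.
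$$
We call $K_e$ the area of the {\em kite} around $e$. These three numbers have the same sign, and the triangulation is {\em Delaunay} if they are non-negative for every $e$. Every flat surface has a Delaunay triangulation, unique up to flips of edges with $\theta_e=0$. In such a triangulation, each $R_v$ is the distance from some point of the surface to the set of cone points~\cite{MS,BS}. In particular $R_v\leq\max_e l_e$.

In a triangle with sides $1,2,3$, put $\eta_1=l_1/(l_2l_3)$, and likewise for $\eta_2,\eta_3$. The law of cosines reads $\cos(\pi\alpha_1)/l_1=(\eta_2+\eta_3-\eta_1)/2$. This defines $y(l)$ for all $l\in\RR_{>0}^E$, and for every core $H$ it gives
\begin{equation}\label{for:eta}
\sum_{e\in H}y_e=\frac12\sum_{\substack{h\text{ at a trivalent}\\ \text{vertex of }H}}\eta_h\ +\sum_{h\text{ outer}}\eta_h .
\end{equation}
Let $\sys(y)$ be the least $y$-length of a cycle, and set
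$$
Y_G=\{y\in\RR_{\geq0}^E:\sys(y)>0\},\qquad \PP Y_G=\{y\in Y_G:\textstyle\sum y_e=1\}.
$$

\begin{lemma}[Penner~\cite{Pen}]\label{lem:penner}
If $l\in\RR_{>0}^E$ and $y(l)\geq0$, then $l$ satisfies the strict triangle inequalities. The map $l\mapsto y(l)$ is a diffeomorphism from the set of such $l$ onto $Y_G$.
\end{lemma}

\begin{proof}
Suppose that $l_1\geq l_2+l_3$ in some triangle, with $l_1$ as large as possible. The formal cosine opposite to $l_1$ is at most $-1$. As $y\geq 0$, the formal cosine across this edge, in a triangle with sides $l_1,l_2',l_3'$, is at least $1$. So $|l_2'-l_3'|\geq l_1$, which contradicts the choice of $l_1$.

In the variables $x=\log l$, the function $F=\sum_h\eta_h$ has positive definite Hessian, and $y=-\frac12\nabla F$. So $l\mapsto y(l)$ is an open embedding. By~\eqref{for:eta}, $y(l)\geq0$ implies $y(l)\in Y_G$. Conversely, let $y\in Y_G$. If the convex function $F(x)+2\langle y,x\rangle$ had no minimum, it would be bounded above on some ray $\RR_{\geq0}x$ with $x\neq0$. Then $\langle y,x\rangle\leq0$, and $x$ satisfies the weak triangle inequalities at every vertex. These force $x\geq0$ with support a core, so $\langle y,x\rangle>0$. This is a contradiction.
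\end{proof}

Thus $\hM$ is glued from the oriented cells $\PP Y_G/\Aut(G)$. A {\em wall} $\{y_e=0\}$ is shared by the two graphs related by the flip of $e$, and they induce opposite orientations on it.

\subsection{A form with constant coefficients}\label{ssec:form}

\begin{definition}
An {\em angle structure} on a graph is a non-negative function $\alpha$ on half-edges, with sum $1$ at each vertex, such that all $\theta_e=1-\alpha_h-\alpha_{\bar h}$ are non-negative. We denote by $\cP_G$ the polytope of pairs $(w,\alpha)$, where $\alpha$ is an angle structure and $w\in\RR_{\geq0}^E$ has sum $1$.
\end{definition}

Euclidean geometry gives the continuous definable map
$$
f\colon\PP Y_G\to\cP_G,\qquad y\mapsto\big((K_e/A)_e,\ \alpha\big).
$$
On $\cP_G$, let $a_i$ be half the sum of the $\theta_e$ around the $i$-th face. Then $a\circ f$ is the type of the surface. For a set of edges $H$ we write $\theta(H)=\sum_{e\in H}\theta_e$. If $H$ is a core, then
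\begin{equation}\label{for:thetaH}
\theta(H)=r_H+\sum_{h\text{ outer}}\alpha_h .
\end{equation}

Let $h^+$ be the half-edge that follows $h$ counterclockwise at its vertex. If $2\pi\phi_h$ denotes the direction of the side $h$ of a triangle in the plane, then
\begin{equation}\label{for:phi}
d\phi_{h^+}-d\phi_h=\tfrac12\,d(\alpha_h+\alpha_{h^+}).
\end{equation}
We define constant $1$-forms $d\phi_h$ on $\cP_G$ by imposing~\eqref{for:phi}, together with $d\phi_h=d\phi_{\bar h}$ on a spanning tree and $d\phi_{h_0}=0$ for one half-edge $h_0$. Summing the differences $d\phi_h-d\phi_{\bar h}$ along $\gamma\in H_1(G,\ZZ)$ gives a {\em holonomy form} $\tau_\gamma$. For a cycle $C$ we have
\begin{equation}\label{for:hol}
\tau_C=\frac{d\arg\lambda(C)}{2\pi},\qquad\text{where }\lambda(C)=\exp\Big(i\pi\sum_{h\text{ outer}}\pm\alpha_h\Big),
\end{equation}
and the sign records the side of $C$ on which $h$ lies. For a flat surface, $\lambda(C)$ is the holonomy along $C$, up to an overall convention for inverses. The holonomy form of the $i$-th face is $\pm da_i$. So $\Theta_0$ and $\Theta$ are the pull-backs by $f$ of constant forms on $\cP_G$, which we denote by the same letters. Up to sign, $\Theta$ is the product of the $\tau_\gamma$ over a basis of $H_1(G,\ZZ)$, and $\Theta_0$ is well defined modulo the $da_i$. Finally we put
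$$
\omega=\sum_{e\in E}dw_e\wedge d\phi_e ,
$$
where $d\phi_e$ is $d\phi_h$ for either half of $e$. Since $\sum dw_e=0$, the class of $\omega$ modulo holonomy forms does not depend on any choice.

\begin{proposition}\label{pr:kite}
If $a$ has no integral coordinate, then $f^*(\omega^{r-1}\wedge\Theta_0)=q(a)\,\nu_a$ on $\M(a)$.
\end{proposition}

\begin{proof}
By Heron's formula, $\partial A/\partial\log(l_e^2)=K_e$. On $V_\lambda$ each edge vector $z_e$ is a linear form and $l_e=|z_e|$. Hence $\partial A=\sum_eK_e\,d\log z_e$. Taking the differential of the imaginary part gives
\begin{equation}\label{for:Omega}
\Omega\coloneqq\frac{i}{2\pi}\partial\bar\partial A=\sum_e dK_e\wedge\frac{d\arg z_e}{2\pi}
=A\,\omega+dA\wedge\Big(d\psi+\sum_ew_e\,d\phi_e\Big),
\end{equation}
where $2\pi\psi$ is the direction of $h_0$. So $\Omega^r=rA^{r-1}dA\wedge d\psi\wedge\omega^{r-1}$. On the other hand, $\Omega^r$ is $r!\,\pi^{-r}\det A$ times the Lebesgue measure, and this factor is $q(a)$ by~\eqref{for:det}. Now integrate over $0\leq A\leq1$ and $0\leq\psi\leq1$.
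\end{proof}

This computation is valid for any geodesic triangulation if we allow negative $w_e$. So the smooth forms $f^*(\omega^{r-1}\wedge\Theta_0)$ along the fibers of $a$, defined in the various charts, agree for non-integral $a$, and by continuity for all $a$. We define
$$
\V(a)\coloneqq\int_{\M(a)}f^*(\omega^{r-1}\wedge\Theta_0),\qquad a\in\Delta_{g,n}^+ .
$$
The integral converges absolutely by (D1). If $a$ has no integral coordinate, then $\Vol(a)$ is finite and equal to $q(a)^{-1}\V(a)$. It remains to compute $\V$.

\subsection{The tropical model}

\begin{definition}
A {\em tropical structure} for $y\in Y_G$ is a pair $(m,\alpha)$, where $m\in\RR_{\geq0}^E$ and $\alpha$ is an angle structure, such that:
\begin{enumerate}[label=(T\arabic*),leftmargin=32pt]
\item $\theta_e=m_ey_e$ for every edge $e$;
\item if $\alpha_h>0$, then $m_h$ is the largest value of $m$ at the vertex of $h$;
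\item along every oriented cycle, the minimum of $\alpha$ over the outgoing half-edges equals its minimum over the incoming half-edges.
\end{enumerate}
\end{definition}

The $m_e$ play the role of side lengths, so (T2) says that the angle opposite to a shorter side is zero. Condition (T3) replaces the identity $\prod_{\rm out}\sin\pi\alpha_h=\prod_{\rm in}\sin\pi\alpha_h$ given by the law of sines.

We also need a substitute for the cotangent in~\eqref{for:K}. For $0<\eps\leq\frac12$, let
$$
\kappa(x)=\max\Big(-1,\ \min\Big(1,\ \frac{1/2-x}{\eps}\Big)\Big),\qquad \kappa_e=\kappa(\alpha_h)+\kappa(\alpha_{\bar h}).
$$
The function $\kappa$ is non-increasing and $\kappa(1-x)=-\kappa(x)$. So $\kappa_e\geq0$, and $\kappa_e=0$ if $\theta_e=0$. At a trivalent vertex $v$ the smallest angle is at most $\frac13$, and the other two have sum at most $1$. Therefore
\begin{equation}\label{for:third}
\sum_{h\text{ at }v}\kappa(\alpha_h)\geq\kappa(1/3)\geq1/3 .
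\end{equation}
In particular some $\kappa_e$ is positive. For this edge $\theta_e>0$, so $m_e>0$ by (T1).

\begin{proposition}\label{pr:tropical}
Every $y\in Y_G$ has a tropical structure. The angles $\alpha$ and the products $m_e\kappa_e$ depend only on $y$, and they do so continuously. On the edges with $y_e>0$, they depend only on the metric graph obtained by contracting the other edges.

If all $y_e$ are positive, then $m$ is unique and positive, its maximum at each vertex is attained on at least two half-edges, and $\max m\leq r/\sys(y)$.
\end{proposition}

We obtain a continuous semialgebraic map
$$
f_\eps\colon\PP Y_G\to\cP_G,\qquad y\mapsto(w,\alpha),\quad w_e=\frac{m_e\kappa_e}{\sum_{e'}m_{e'}\kappa_{e'}}.
$$
In general $a\circ f_\eps\neq a\circ f$, so we compare the two maps for all types at once.

\begin{theorem}\label{th:comparison}
For every $\eps\in(0,\frac12]$ and every smooth function $\rho$ on $\RR^n$,
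\begin{equation}\label{for:comparison}
\int_{\Delta_{g,n}^+}\rho\,\V\,da=\sum_G\frac1{|\Aut(G)|}\int_{\PP Y_G}f_\eps^*\big(\rho(a)\,\omega^{r-1}\wedge\Theta\big).
\end{equation}
\end{theorem}

\begin{proposition}\label{pr:nomass}
Let $a_0\in\Delta_{g,n}^+$. Let $B$ be the set of points in the closure of $f(\PP Y_G)$ at which $a=a_0$ and $\min_h\alpha_h=0$. Then $\omega^{r-1}\wedge\Theta_0$ vanishes on $B$.
\end{proposition}

\subsection{Computation of Veech volumes}

We now prove Theorem~\ref{th:main}. The value $\eps=\frac12$ gives the formula, and the limit $\eps\to0$ gives the degree.

\subsubsection{Piecewise polynomiality}
By Proposition~\ref{pr:tropical}, the rule $y=\theta/m$ identifies the interior of $\PP Y_G$ with the set of pairs $(m,\alpha)$ that satisfy $m>0$, $\theta>0$, (T2) and (T3), where $m$ is taken up to scale. Fix the weak ordering of the numbers $m_e$. Then (T2) says that certain angles vanish, and (T3) defines a finite union of rational polyhedra. So the interior of $\PP Y_G$ is a finite disjoint union of products $S\times Q$, where $S$ is the open simplex of all $m$ with a given weak ordering and $Q$ is a relatively open rational polytope of angle structures. We keep the products of dimension $3r-1$, with the orientation of $\PP Y_G$.

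Let $E'$ be a level set of $m$. By (T2), $\theta(E')$ is $|E'|$ minus the number of vertices at which the maximum of $m$ is attained on $E'$. It is therefore a positive integer, constant on $S\times Q$. So the normalization $\sum m_e\theta_e=1$ does not involve $\alpha$, and it makes $S$ a rational simplex.

For $\eps=\frac12$ we have $\kappa_e=2\theta_e$, so $w_e=m_e\theta_e$. Let $Q(a)$ be the slice of $Q$ over $a$. By Theorem~\ref{th:comparison}, for almost every $a$,
\begin{equation}\label{for:V}
\V(a)=\sum_G\frac1{|\Aut(G)|}\sum_{S\times Q}\ \int_{S\times Q(a)}\Big(\sum_e d(m_e\theta_e)\wedge d\phi_e\Big)^{r-1}\wedge\Theta_0 .
\end{equation}
Here only the polytopes $Q$ on which $a$ is a submersion occur, since $\Theta$ vanishes on the others. The integrands are polynomial forms with rational coefficients. Over each open chamber of a suitable rational arrangement, the slices $Q(a)$ have constant combinatorial type, and their vertices are affine functions of $a$ with rational coefficients. After triangulating the slices, we see that the right-hand side of~\eqref{for:V} is a polynomial with rational coefficients on each open chamber.

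\subsubsection{The degree}
Fix a product $S\times Q$, now normalized by $\max m=1$. The edges with $m_e=1$ form a core whose outer angles vanish. It has a trivalent vertex, by~\eqref{for:thetaH} and $\theta>0$. At its bivalent vertices the two values of $\kappa$ cancel, so~\eqref{for:third} gives $\sum m_e\kappa_e\geq\frac13$.

Cut $Q$ into pieces according to whether each $\alpha_h$ lies below, in, or above $[\frac12-\eps,\frac12+\eps]$. Fix one such pattern, and let $J$ be the set of half-edges in the middle range. Let $L$ be the subspace of the affine span of $Q$ on which $\alpha_h=\frac12$ for all $h\in J$. If $L$ is empty, then the piece is empty for small $\eps$. Otherwise write
$$
\alpha=\beta+\eps u ,
$$
where $\beta\in L$, and $u$ lies in a fixed complement of the direction of $L$ in the direction of $Q$.

On the piece, $\kappa(\alpha_h)=-u_h$ for $h\in J$, and $\kappa(\alpha_h)$ is a constant $\pm1$ otherwise. The numbers $(u_h)_{h\in J}$ determine $u$, so $u$ and $\beta$ are bounded uniformly in $\eps$. Moreover $w$ is a rational function of $(m,u)$ that does not depend on $\eps$ or $\beta$, and its denominator is at least $\frac13$ on the piece. The piece is defined by finitely many inequalities $\ell(\beta)+\eps\ell'(u)\geq0$, strict or not, with $\ell$ and $\ell'$ affine. If $\ell$ is identically zero, such an inequality involves only $u$. Otherwise it tends almost everywhere to a condition on $\beta$ as $\eps\to0$. So the indicator function of the piece tends almost everywhere to that of a product $U\times Q'$ of polytopes, with $Q'\subset L$.

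By dominated convergence, the contribution of the piece to~\eqref{for:comparison} tends to
$$
\int_{S\times U\times Q'}\rho(a(\beta))\,\Big(\sum_e dw_e(m,u)\wedge d\phi_e(\beta)\Big)^{r-1}\wedge\Theta(\beta).
$$
This form has degree exactly $(r-1)+(r+1)=2r$ in the differentials $d\beta$. So the integral is zero unless $\dim Q'=2r$ and $a$ is a submersion on $Q'$. In that case it is a constant times $\int_{Q'}\rho(a(\beta))\,d\beta$. Hence $\V$ is almost everywhere a finite linear combination of the volumes of the slices $Q'(a)$. These slices have dimension $2r-(n-1)=4g-3+n$, so their volumes are piecewise polynomial of degree at most $4g-3+n$. The polynomials in~\eqref{for:V} therefore obey the same bound.

\subsubsection{From almost every type to every type}

\begin{proof}[End of the proof of Theorem~\ref{th:main}]
Let $a_0\in\Delta_{g,n}^+$ lie in the closure of a chamber, and let $P$ be the polynomial given by~\eqref{for:V} on this chamber. We must show that $\V(a_0)=P(a_0)$. By Fubini's theorem, there is a segment $a(t)$ from $a(0)=a_0$ into the chamber such that, for almost every $t$, we have $\V(a(t))=P(a(t))$ and the walls have measure zero in $\M(a(t))$. We let $t\to0$ through such values.

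Put $\sigma=\min_h\alpha_h$. If $\theta_e=0$, then each angle opposite to $e$ is the sum of two other angles. So $\sigma$ is unchanged by flips, and it is a continuous function on $\hM$. The sets $\{\sigma\geq\delta\}$, for $\delta>0$, are compact by the law of sines. Choose a continuous function $\chi\colon\RR_{\geq0}\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Split the integral that defines $\V(a(t))$ into two parts, with weights $1-\chi(\sigma/\delta)$ and $\chi(\sigma/\delta)$. We let first $t\to0$ and then $\delta\to0$.

The first weight has compact support and $a$ is a submersion. So the first part is continuous in $t$, and its double limit is $\V(a_0)$. By (D3), the contribution of a cell $\PP Y_G$ to the second part tends, as $t\to0$, to $\int_{Z_0}\chi(\sigma/\delta)\,\omega^{r-1}\wedge\Theta_0$. Here $Z_0$ is a chain in the closure of $f(\PP Y_G)$ that lies over $a_0$ and does not depend on $\delta$. As $\delta\to0$, this tends to the integral over $Z_0\cap B$, which is zero by Proposition~\ref{pr:nomass}. Hence $P(a_0)=\V(a_0)$.
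\end{proof}

\section{Existence and uniqueness of tropical structures}\label{sec:tropical}

Here we prove Proposition~\ref{pr:tropical}. Conditions (T1)--(T3) make sense on graphs with vertices of any valence, and we use this for uniqueness.

\subsection{Uniqueness}
Suppose first that $y>0$. Consider the convex function $\frac12\sum\theta_e^2/y_e$ on the product of simplices
$$
\Pi=\{\alpha\geq0:\text{the sum at each vertex is }1\}.
$$
Its derivative in $\alpha_h$ is $-m_h$, where $m=\theta/y$. So (T2) says exactly that $\alpha$ is a minimizer. The function is strictly convex in $\theta$, so $\theta$ and $m$ are unique.

Let $\alpha\neq\alpha'$ have the same $\theta$ and satisfy (T3). Their difference is a non-zero flow without sources. So there is an oriented cycle with $\alpha'>\alpha$ on its outgoing half-edges and $\alpha'<\alpha$ on its incoming half-edges. Then
$$
\min_{\rm out}\alpha'>\min_{\rm out}\alpha=\min_{\rm in}\alpha>\min_{\rm in}\alpha',
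$$
which contradicts (T3).

Now suppose that $y_e=0$, where $e=\{h,\bar h\}$ joins $v$ to $v'$. Since $\sys(y)>0$, the edge is not a loop. By (T1), $\alpha_h+\alpha_{\bar h}=1$. So $\alpha_{\bar h}$ is the sum of the angles at $v$ other than $\alpha_h$, and symmetrically. It follows that the remaining angles determine $\alpha_h$ and $\alpha_{\bar h}$, and that they form an angle structure on $G/e$.

This structure is again tropical. For (T2), suppose that $\alpha_{h'}>0$ for some $h'\neq h$ at $v$. Then $\alpha_{\bar h}>0$, so $m_e$ is maximal at $v'$, and $m_{h'}\geq m_e$. For (T3), lift a cycle of $G/e$ to a cycle of $G$. If the lift leaves $v$ through $h$, then $\alpha_h$ is at least the next outgoing angle, and $\alpha_{\bar h}$ is at least the previous incoming angle. So neither of them affects the minima.

Contracting the edges of length zero one at a time brings us back to the first case. On the contracted edges $m_e\kappa_e=0$. This proves the uniqueness statements of the proposition.

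\subsection{Existence and continuity}
Let $G$ be trivalent and $y>0$. Among the minimizers of $\sum\theta_e^2/y_e$ on $\Pi$, choose one whose list of angles, sorted in increasing order, is lexicographically largest. With $m=\theta/y$, conditions (T1) and (T2) hold. Suppose that $\min_{\rm out}\alpha<\min_{\rm in}\alpha$ on some oriented cycle. Add a small constant to the outgoing angles and subtract it from the incoming ones. This preserves $\theta$ and increases the sorted list. So (T3) holds.

Let $N=\{e:m_e\leq0\}$. By (T2), a half-edge of $N$ with positive angle lies at a vertex whose three half-edges are all in $N$. There are at most $\frac23|N|$ such vertices, so $0\geq\theta(N)\geq|N|-\frac23|N|$. Hence $N$ is empty. Thus $m>0$ and $\theta>0$, and $(m,\alpha)$ is a tropical structure.

If the maximum of $m$ at a vertex were attained only at $h$, then $\alpha_h=1$ and $\theta_h\leq0$, which is impossible. So the edges on which $m$ attains its global maximum form a core. For a cycle $C$ in this core, $\sys(y)\max m\leq\theta(C)\leq\theta(G)=r$.

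This bound is locally uniform on $Y_G$, and conditions (T1)--(T3) are closed. Passing to limits gives a tropical structure, with the same bound, for every $y\in Y_G$. Compactness and uniqueness then give continuity. \qed

\section{Comparison of the two models}\label{sec:comparison}

To prove Theorem~\ref{th:comparison}, we join $f$ to $f_\eps$ by straight lines. At infinity both maps reduce to the corresponding maps of a smaller graph, and this makes the boundary term vanish.

\subsection{Degenerations}

The space $Y_G$, the maps $f$ and $f_\eps$, Lemma~\ref{lem:penner} and Proposition~\ref{pr:tropical} apply without change to any trivalent ribbon graph, connected or not.

Let $H$ be a core of $G$ none of whose components is a cycle. Erasing its bivalent vertices gives a trivalent ribbon graph $\oH$ with $3r_H$ edges. Each edge of $\oH$ is a {\em string} of edges of $H$. Let $\cP_G^H$ be the face of $\cP_G$ on which $w$ is supported in $H$ and the outer angles of $H$ vanish. There is a linear map $p_H\colon\cP_G^H\to\cP_{\oH}$, which sums $w$ along each string and keeps the angles at the trivalent vertices.

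\begin{lemma}\label{lem:limit}
Take a sequence of positive vectors of $\PP Y_G$ that converges to a point outside $\PP Y_G$. Suppose that its images under $f$ and $f_\eps$ converge to $x$ and $x'$. Then one of the following holds.
\begin{enumerate}[label=(\alph*),leftmargin=24pt]
\item There is a cycle $C$ such that $\theta(C)=0$ at both $x$ and $x'$.
\item There are a core $H\neq G$ with no cycle component, and a point $\bar y\in\PP Y_{\oH}$, such that $x,x'\in\cP_G^H$, $p_H(x)=f(\bar y)$ and $p_H(x')=f_\eps(\bar y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass to subsequences freely. Rescale so that $\sys(y)=1$, and let $y$ converge in $[0,\infty]^E$. Let $H$ be the largest core on which the limit is finite. It exists because some cycle has length $1$. Also $H\neq G$, since otherwise the sequence would converge in $\PP Y_G$. We show, for each model, that $\theta$ tends to $0$ on every cycle component of $H$. If there is no such component, we show that (b) holds, with $\bar y$ given up to scale by summing the limit of $y$ along strings. Note that $\sys(\bar y)\geq1$.

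\smallskip
\noindent{\em The Euclidean model.} We have $l_ey_e\leq2$. By the triangle inequalities, the limit of $l/\max l$ has a core as its support. This core contains an edge on which the limit of $y$ is positive, so $\max l$ is bounded. We may thus assume that $l$ converges. The support of the limit is empty, or it is a core on which $y$ stays bounded. So $l\to0$ outside $H$.

All the terms $\eta_h$ in formula~\eqref{for:eta} for $H$ are bounded. At a trivalent vertex of $H$ we have $l_1^{-2}=\eta_2\eta_3$, so the three sides stay away from $0$. At a bivalent vertex with outer side $1$, we have
$$
\Big|\frac1{l_2}-\frac1{l_3}\Big|\leq\eta_1,\qquad 4\sin^2\frac{\pi\alpha_1}2\leq\frac{l_1^2}{l_2l_3}=l_1\eta_1\to0 .
$$
So the outer angles tend to $0$. By~\eqref{for:thetaH}, $\theta$ tends to $0$ on the cycle components.

Suppose that there is no such component. By the first inequality, the limit of $l$ is positive on $H$. It is constant along strings, because the outer sides tend to $0$. So it defines lengths $\bar l$ on $\oH$. Now $\eta_1\to0$ at each bivalent vertex, and $\eta_1$ is the contribution of that vertex to the sum of $y$ along its string. Hence $y(\bar l)=\bar y$. By Lemma~\ref{lem:penner}, $\bar l$ is the Delaunay metric attached to $\bar y$. At the trivalent vertices, $\alpha_h$ and $K_h$ converge to those of $\bar l$. Since $R_v\leq\max l$, formula~\eqref{for:K} gives $K_h\to0$ outside $H$. At a bivalent vertex the area of the triangle tends to $0$, so $K_2+K_3\to0$. This proves that $x\in\cP_G^H$ and $p_H(x)=f(\bar y)$.

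\smallskip
\noindent{\em The tropical model.} Since $\max m\leq r$, we may assume that $(m,\alpha)$ converges, and we work with the limit. It satisfies (T2) and (T3), and it satisfies (T1) where $y$ is finite. Where $y$ is infinite, $m=0$. The maximum of $m$ at each vertex is attained at least twice, so the support of $m$ is empty or a core. Hence $m=0$ outside $H$.

Let $N=\{e\in H:m_e=0\}$, and let $V_0$ be the set of vertices of $H$ at which $m$ vanishes identically. By (T1) we have $\theta(N)=0$. With (T2) this gives
$$
|N|=\sum_{h\text{ in }N}\alpha_h\leq|V_0| .
$$
Each vertex of $V_0$ carries at least two of the $2|N|$ half-edges of $N$. So it carries exactly two, and every half-edge of $N$ lies at a vertex of $V_0$. Thus $N$ is a union of cycle components of $H$. On all other components $m>0$, so their outer angles vanish by (T2). In both cases $\theta=0$ on a cycle component.

Suppose that there is no such component. At a bivalent vertex, the two half-edges of $H$ have the same $m$, and their angles add up to $1$. So $m$ is constant along strings, and $\theta_e$ and $\kappa_e$ add up along strings to the corresponding quantities of $\oH$. This gives (T1) and (T2) for $(\oH,\bar y)$. Along an oriented string, each outgoing angle exceeds the previous one by some $\theta_e\geq0$. In the same way the incoming angles do not increase. So the bivalent vertices do not affect the minima in (T3). We have found a tropical structure for $\bar y$, and therefore $x'\in\cP_G^H$ and $p_H(x')=f_\eps(\bar y)$.
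\end{proof}

\subsection{The boundary term}

For a cycle $C$, let $B_C$ be the face $\{\theta(C)=0\}$ of $\cP_G$. For a core $H\neq G$ with no cycle component, let
$$
B_H=p_H^{-1}\big\{(1-s)f(\bar y)+sf_\eps(\bar y):\ \bar y\in\PP Y_{\oH},\ 0\leq s\leq1\big\}\subset\cP_G^H .
$$

\begin{lemma}\label{lem:null}
The form $\omega^{r-1}\wedge\Theta$ vanishes on $B_C$ and on $B_H$.
\end{lemma}

\begin{proof}
On $B_C$ we have $\tau_C=0$, by~\eqref{for:thetaH} and~\eqref{for:hol}. So $\Theta$ vanishes there.

Let $T$ be a tangent space to a stratum of $B_H$. We may assume that $\Theta|_T\neq0$, that is, the holonomy forms of a basis of $H_1(G)$ are independent on $T$. Let $T_0\subset T$ be their common kernel. We must show that $\omega^{r-1}|_{T_0}=0$.

Let $c$ be the number of components of $H$. By the definition of $B_H$, we have $\dim p_H(T)\leq3r_H$. The holonomy forms of $H_1(H)$ span a space of dimension $r_H+c$, and they factor through $p_H$ by~\eqref{for:hol}. So $\dim p_H(T_0)\leq2r_H-c$. On $T_0$, formula~\eqref{for:phi} shows that $d\phi_e$ is constant along strings, and that $d\phi_e-d\phi_{e'}$ factors through $p_H$ when $e$ and $e'$ lie in the same component. Since $\sum dw_e=0$, the form $\omega|_{T_0}$ factors through $p_H$ and $c-1$ further linear forms, the relative directions of the components. Its rank is therefore at most $2r_H-1<2r-2$.
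\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comparison}]
The form $\xi=\rho(a)\,\omega^{r-1}\wedge\Theta$ on $\cP_G$ is closed, because $da_i\wedge\Theta=0$. The left-hand side of~\eqref{for:comparison} is $\sum_G|\Aut(G)|^{-1}\int_{\PP Y_G}f^*\xi$. Apply (D2) to the graph of the homotopy $(1-s)f+sf_\eps$ over $\PP Y_G\times[0,1]$. It expresses $\int f_\eps^*\xi-\int f^*\xi$ as a sum of integrals over the walls, plus an integral over a chain at infinity. This last chain consists of limit points of the graph that lie over the complement of $\PP Y_G$ in the closed simplex.

By Lemma~\ref{lem:limit}, the chain at infinity projects into the union of the sets $B_C$ and $B_H$. By Lemma~\ref{lem:null}, it contributes zero.

On a wall $\{y_e=0\}$, the homotopy takes values in the face $\{w_e=\theta_e=0\}$. The weights and angles of $G/e$ are coordinates on this face. In these coordinates $f$ is unchanged by the flip of $e$, by the inscribed angle theorem. So is $f_\eps$, by Proposition~\ref{pr:tropical}. The restriction of $\xi$ also depends only on $G/e$. Indeed, if we put $e$ in the spanning tree, then $\alpha_h+\alpha_{\bar h}=1$ shows that~\eqref{for:phi} holds at the merged vertex. The two cells adjacent to the wall induce opposite orientations on it, so the wall terms cancel in the sum over $G$.
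\end{proof}

\section{Degenerations at a fixed type}\label{sec:cylinders}

It remains to prove Proposition~\ref{pr:nomass}. The argument is again a rank computation. The new feature is that $\Theta_0$, unlike $\Theta$, need not vanish when a long separating cylinder forms.

\begin{lemma}\label{lem:K}
For a Delaunay triangulation of area $1$, we have $|K_h|\leq2$ for all $h$.
\end{lemma}

\begin{proof}
By continuity we may assume that all $\theta_e$ are positive. If $K_h<0$, then $\alpha_{\bar h}<1-\alpha_h<\frac12$, so the circumradius is strictly larger at $\bar h$ than at $h$. Fix such a half-edge $h$, at a vertex $v$, and let $W=\{u:R_u\leq R_v\}$. The area of the triangles of $W$ is the sum of the $K_{h'}$ over the half-edges at $W$. The edge of $h$ contributes $K_h$. Any other edge $e$ contributes at most $K_e$: if only its half $h'$ is at $W$, then $K_{\bar h'}\geq0$ by the first remark. Hence $0\leq K_h+1$. So $K_h\geq-1$ for all $h$, and $K_h=K_e-K_{\bar h}\leq2$.
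\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:nomass}]
Normalize the area to $1$. Before taking the closure, adjoin to $(w,\alpha)$ the coordinates $K_h\in[-2,2]$ and $l_e,R_v\in[0,\infty]$. We obtain a compact definable set that projects onto $B$, and it is enough to prove the vanishing on this set. Take a stratum $Z$ on which each $l_e$ and each $R_v$ is identically $0$, identically $\infty$, or smooth, finite and positive.

Suppose that $\omega^{r-1}\wedge\Theta_0$ is non-zero at some point of $Z$. Then the holonomy is a submersion from a neighborhood of this point to the torus of dimension $2g$. After moving the point slightly, we may assume:
\begin{equation}\label{for:generic}
\text{$\lambda(C)\neq1$ for every cycle $C$ of $G$ that does not separate $\Sigma$.}
\end{equation}
Let $Z'$ be the local fiber of the holonomy through this point, so that $\omega^{r-1}|_{Z'}\neq0$. Let a factor $\CC^*$ rescale and rotate all the data. By the last expression in~\eqref{for:Omega}, the form
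$$
\Omega=\sum_v\Omega_v,\qquad\Omega_v=\sum_{h\text{ at }v}dK_h\wedge d\phi_h,
$$
has rank at least $2r$ at some point of $Z'\times\CC^*$. Here $\phi_h$ includes the rotation, and $d\phi_h=d\phi_{\bar h}$ on every edge. We show that the rank is smaller.

\smallskip
\noindent{\em Vertices with $R_v=\infty$.} By~\eqref{for:K} and Lemma~\ref{lem:K}, the angles at such a vertex lie in $\{0,\frac12,1\}$. Let $U$ be a component of the subgraph spanned by these vertices. All the $d\phi_h$ at $U$ are equal, so $U$ contributes a form $dA_U\wedge d\phi_U$ of rank at most $2$, where $A_U$ is its area.

The area of a triangle is $l_1l_2l_3/4R$, so $A_U=0$ unless some side at $U$ is infinite. The infinite edges, if there are any, form a core by the triangle inequalities, and its vertices have $R_v=\infty$. On these edges $\theta_e=0$, because $\cot'\leq-1$ gives $K_e\geq\frac\pi4l_e^2\theta_e$. Let $c$ be the number of components $U$ that contain an infinite edge. We can choose in them disjoint cycles $C_1,\ldots,C_c$ with $\theta(C_j)=0$. Then $\lambda(C_j)=1$ by~\eqref{for:thetaH} and~\eqref{for:hol}, so each $C_j$ separates $\Sigma$ by~\eqref{for:generic}. These vertices contribute rank at most $2c$ in all.

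\smallskip
\noindent{\em Vertices with $R_v<\infty$.} A finite side at a vertex with $R_v=\infty$ has $|\cos\pi\alpha_h|=1$, so it has length $0$ by~\eqref{for:K} and Lemma~\ref{lem:K}. Hence the edges with $0<l_e<\infty$, if there are any, form a core whose vertices have finite radius. Let $H$ be this core with its cycle components removed, with $r_H=0$ if it is empty.

At a vertex of finite radius, a side of length $0$ has $K_h=0$. If exactly one side has length $0$, then the other two are parallel and their $K_h$ add up to $0$. So $\Omega_v=0$ unless $v$ is a trivalent vertex of $H$. The triangles at these vertices are non-degenerate, and they glue along $\oH$ into closed flat surfaces whose holonomy is constant on $Z'$. This holonomy is non-trivial on each component. In genus $0$ this is because $k$ positive integers cannot add up to $k-2$. In positive genus the component contains two cycles with non-zero intersection number, and~\eqref{for:generic} applies. So the edge vectors vary in a complex vector space of dimension $r_H$. By~\eqref{for:Omega}, the sum of these $\Omega_v$ is pulled back from that space, and its rank is at most $2r_H$.

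\smallskip
\noindent{\em The count.} It remains to check that $r_H+c<r$. Call an edge or a vertex {\em free} if it is not in the disjoint union $H\sqcup C_1\sqcup\cdots\sqcup C_c$. Then $r-r_H$ is the number of free edges minus the number of free vertices.

The cycles $C_j$ cut $\Sigma$ into $c+1$ regions, and each region contains a free edge. For $c=0$ this says that $H\neq G$, which holds because some angle vanishes. For $c\geq1$, each $C_j$ has an outer half-edge on each of its two sides, and the edge of this half-edge is free. Otherwise $C_j$ would bound a face, and the corresponding coordinate of $a_0$ would be $\theta(C_j)/2=0$.

The three half-edges at a free vertex belong to free edges of the same region. So each region has at least $\frac32$ times as many free edges as free vertices, and it has at least one free edge. It therefore has strictly more free edges than free vertices, and $r-r_H\geq c+1$. Thus $\Omega$ has rank at most $2r_H+2c\leq2r-2$, which is the required contradiction.
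\end{proof}

\begin{thebibliography}{BCGGM19b}

\bibitem[BCGGM19a]{BCGGM1}
M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, and M.~M\"oller.
\newblock The moduli space of multi-scale differentials.
\newblock {\em arXiv:1910.13492}, 2019.

\bibitem[BCGGM19b]{BCGGM2}
M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, and M.~M\"oller.
\newblock Strata of $k$-differentials.
\newblock {\em Algebr. Geom.}, 6(2):196--233, 2019.

\bibitem[BHPSS23]{BHPSS}
Y.~Bae, D.~Holmes, R.~Pandharipande, J.~Schmitt, and R.~Schwarz.
\newblock Pixton's formula and Abel--Jacobi theory on the Picard stack.
\newblock {\em Acta Math.}, 230(2):205--319, 2023.

\bibitem[BS07]{BS}
A.~I. Bobenko and B.~A. Springborn.
\newblock A discrete Laplace--Beltrami operator for simplicial surfaces.
\newblock {\em Discrete Comput. Geom.}, 38:740--756, 2007.

\bibitem[CDE17]{CDE}
S.~Charbonnier, F.~David, and B.~Eynard.
\newblock Local properties of the random Delaunay triangulation model and topological 2D gravity.
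\newblock {\em arXiv:1701.02580}, 2017.

\bibitem[CMZ24]{CMZ}
M.~Costantini, M.~M\"oller, and J.~Zachhuber.
\newblock The area is a good enough metric.
\newblock {\em Ann. Inst. Fourier}, 74(3):1017--1059, 2024.

\bibitem[CSS21]{CSS}
M.~Costantini, A.~Sauvaget, and J.~Schmitt.
\newblock Integrals of psi-classes over higher double ramification cycles.
\newblock {\em arXiv:2112.04238}, 2021.

\bibitem[DM96]{DM}
L.~van den Dries and C.~Miller.
\newblock Geometric categories and o-minimal structures.
\newblock {\em Duke Math. J.}, 84:497--540, 1996.

\bibitem[Fuj80]{Fuj}
S.~Fujishige.
\newblock Lexicographically optimal base of a polymatroid with respect to a weight vector.
\newblock {\em Math. Oper. Res.}, 5:186--196, 1980.

\bibitem[GLSW18]{GLSW}
X.~Gu, F.~Luo, J.~Sun, and T.~Wu.
\newblock A discrete uniformization theorem for polyhedral surfaces.
\newblock {\em J. Differential Geom.}, 109:223--256, 2018.

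\bibitem[GP20]{GP}
S.~Ghazouani and L.~Pirio.
\newblock Moduli spaces of flat tori and elliptic hypergeometric functions.
\newblock {\em M\'em. Soc. Math. Fr.}, 164, 2020.

\bibitem[Har75]{Har}
R.~M. Hardt.
\newblock Topological properties of subanalytic sets.
\newblock {\em Trans. Amer. Math. Soc.}, 211:57--70, 1975.

\bibitem[KN18]{KN}
V.~Koziarz and D.-M. Nguyen.
\newblock Complex hyperbolic volume and intersection of boundary divisors in moduli spaces of pointed genus zero curves.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 51(6):1549--1597, 2018.

\bibitem[Koh71]{Koh}
E.~Kohlberg.
\newblock On the nucleolus of a characteristic function game.
\newblock {\em SIAM J. Appl. Math.}, 20:62--66, 1971.

\bibitem[Kon92]{Kon}
M.~Kontsevich.
\newblock Intersection theory on the moduli space of curves and the matrix Airy function.
\newblock {\em Comm. Math. Phys.}, 147:1--23, 1992.

\bibitem[McM17]{McM}
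C.~T. McMullen.
\newblock The Gauss--Bonnet theorem for cone manifolds and volumes of moduli spaces.
\newblock {\em Amer. J. Math.}, 139(1):261--291, 2017.

\bibitem[MS91]{MS}
H.~Masur and J.~Smillie.
\newblock Hausdorff dimension of sets of nonergodic measured foliations.
\newblock {\em Ann. of Math.}, 134:455--543, 1991.

\bibitem[Ngu22]{Ngu1}
D.-M. Nguyen.
\newblock Volume forms on moduli spaces of $d$-differentials.
\newblock {\em Geom. Topol.}, 26(7):3173--3220, 2022.

\bibitem[Ngu23]{Ngu2}
D.-M. Nguyen.
\newblock Intersection theory and volumes of moduli spaces of flat metrics on the sphere (with an appendix by V.~Koziarz and D.-M. Nguyen).
\newblock {\em arXiv:2307.01728}, 2023.

\bibitem[Pen87]{Pen}
R.~C. Penner.
\newblock The decorated Teichm\"uller space of punctured surfaces.
\newblock {\em Comm. Math. Phys.}, 113:299--339, 1987.

\bibitem[Riv94]{Riv}
I.~Rivin.
\newblock Euclidean structures on simplicial surfaces and hyperbolic volume.
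\newblock {\em Ann. of Math.}, 139:553--580, 1994.

\bibitem[Sau20]{Sau}
A.~Sauvaget.
\newblock Volumes of moduli spaces of flat surfaces.
\newblock {\em arXiv:2004.03198}, 2020.

\bibitem[Sch69]{Sch}
D.~Schmeidler.
\newblock The nucleolus of a characteristic function game.
\newblock {\em SIAM J. Appl. Math.}, 17:1163--1170, 1969.

\bibitem[Spe24]{Spe}
P.~Spelier.
\newblock Polynomiality of the double ramification cycle.
\newblock {\em arXiv:2401.17421}, 2024.

\bibitem[Thu98]{Thu}
W.~P. Thurston.
\newblock Shapes of polyhedra and triangulations of the sphere.
\newblock {\em Geom. Topol. Monogr.}, 1:511--549, 1998.

\bibitem[TWZ26]{TWZ}
H.~Tan, X.~Wang, and Y.~Zhang.
\newblock Weil--Petersson volumes for arbitrary cone angles.
\newblock {\em arXiv:2612.48371}, 2026.

\bibitem[Val25]{Val}
G.~Valette.
\newblock On subanalytic geometry.
\newblock {\em arXiv:2507.23622}, 2025.

\bibitem[Vee93]{Vee}
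W.~A. Veech.
\newblock Flat surfaces.
\newblock {\em Amer. J. Math.}, 115(3):589--689, 1993.

\end{thebibliography}

\end{document}
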